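\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{{\bf Theorem}}
\newtheorem{corollary}[subsection]{{\bf Corollary}}
\newtheorem{proposition}[subsection]{{\bf Proposition}}
\newtheorem{lemma}[subsection]{{\bf Lemma}}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Cp}{\mathbb{C}_p}

\begin{document}
\title[Centralizers and Noether's problem]
{Groups with small centralizers and their fields of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
\noindent
We give a necessary condition for a positive answer to Noether's problem over
$\mathbb{C}$ which involves only orders of centralizers and applies in every
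nilpotency class. As a consequence, for every $c$ and every large prime $p$ there
is a two-generator $p$-group $Q$ such that the problem has a negative answer for
all groups of exponent $p$ and class at most $c$ that map onto $Q$.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

\noindent
Noether's problem for a finite group $G$ asks whether $\mathbb{C}(V)^G$ is a
rational function field, where $V$ is a faithful complex representation of $G$.
The problem comes from inverse Galois theory, and for that purpose a weaker
property is enough. Saltman \cite{Sal82,Sal84a} proved that $G$ has a generic
Galois extension over $\mathbb{C}$ if and only if $\mathbb{C}(V)^G$ is {\it retract
rational}. This property is independent of $V$ and is implied by stable
rationality. One would like to recognize from the structure of $G$ when it holds.

The first negative answers \cite{Sal84b} were obtained from the unramified Brauer
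group, which Bogomolov \cite{Bog88} identified with a subgroup $\B_0(G)$ of the
Schur multiplier. For groups of order $p^5$, $p>3$, Moravec \cite{Mor12} and
Hoshi, Kang, and Kunyavski\u\i\ \cite{HKK13} showed that $\B_0(G)\neq 0$ exactly in
the family $\Phi_{10}$ of James's list \cite{Jam80}. Peyre \cite{Pey08} found
counterexamples with $\B_0(G)=0$ by using unramified cohomology of degree three.
With the same invariant, Hoshi, Kang, and Yamasaki \cite{HKY20} obtained a negative
answer for $\Phi_6$ and $\Phi_7$ when $p=5,7$.

These methods require a cohomology class that is both unramified and nonzero in
$\mathbb{C}(V)^G$. Small centralizers make many classes unramified, but such classes
often vanish. Moreover, a class which is nonzero for $G$ may vanish for a group
mapping onto $G$; a central extension already kills all of $\B_0(G)$ under
inflation. The purpose of this paper is to show that small centralizers are an
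obstruction by themselves.

By a {\it filtration of length $c$} of a group $H$ we mean a chain
$H=H_1\ge H_2\ge\cdots$ of subgroups with $[H_i,H_j]\le H_{i+j}$ and $H_{c+1}=1$.
The lower central series of a group of class at most $c$ is an example. For a
group $P$ of order $p^n$, put $e(P)=4n$ if $P$ is elementary abelian, and
$e(P)=2n(n+1)$ otherwise. Our main result is the following.

\begin{theorem}
\label{t:main}
Let $G$ be a finite group such that $\mathbb{C}(V)^G$ is retract rational. Let $p$
be an odd prime, $N$ a proper normal subgroup of $G$ of $p$-power index, and $H$ a
subgroup of $G$ of exponent $p$ with a filtration of length $c$. Then there exists
$g\in G\setminus N$ such that
$$\log_p|C_G(g)N/N|\ \ge\ \frac1c\sum_{i=1}^c\log_p|H_iN/N|\ -\ \frac{e(G/N)}{p-1}.$$
\end{theorem}

For groups of order $p^m$ with $m$ fixed and $p$ large, the error term can be
dropped.

\begin{corollary}
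\label{c:large}
Let $G$ have order $p^m$, exponent $p$ and class $c$, where $p>2cm(m+1)+1$. If
$\mathbb{C}(V)^G$ is retract rational, then for every proper normal subgroup $N$ of
$G$ there exists $g\in G\setminus N$ with
$$|C_G(g)N/N|^c\ \ge\ \prod_{i=1}^c|\gamma_i(G)N/N|.$$
\end{corollary}

Equality holds for the Heisenberg group of order $p^3$ and its centre. Since
centralizers modulo $N$ can only shrink when we pass to a group mapping onto $G$,
the obstruction persists in such groups.

\begin{corollary}
\label{c:covers}
Let $p$, $c$ and $Q$ be as in one of the following cases.
\begin{enumerate}
\item[(a)] $c\ge2$, $p>8c$, and $Q$ is the relatively free group of exponent $p$
and class $2$ on $2c+1$ generators.
\item[(b)] $c=2^j-1$ with $j\ge3$, $p>2^{3j+2}$, and $Q$ is the relatively free
group of exponent $p$ and class $2j$ on two generators.
\end{enumerate}
Let $G$ be any finite group that maps onto $Q$ and whose Sylow $p$-subgroups have
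exponent $p$ and class at most $c$. Then $\mathbb{C}(V)^G$ is not retract rational.
\end{corollary}

The order of $G$ is not bounded here. Some restriction on $G$ is necessary,
because groups of class two are quotients of iterated wreath products of cyclic
groups \cite{KNS10}, and these have generic Galois extensions \cite{Sal82}.

The closest earlier result that we know is due to Erol and Valloni \cite{EV26}.
Using unramified differential forms, they constructed a finite connected group
scheme in characteristic $p\ge5$, a central extension of $\alpha_p^3$ by $\mu_p^3$,
such that Noether's problem fails for every finite group scheme mapping onto it.
They also observed that in characteristic zero a negative answer need not pass to
covering groups. Corollary \ref{c:covers} is a counterpart of their theorem for
ordinary finite groups over $\mathbb{C}$. The use of differential forms modulo $p$
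against complex rationality goes back to Koll\'ar \cite{Kol95}, and reduction
modulo $p$ of Noether's problem was studied by Ambrosi and Valloni \cite{AV25}.

Our proof compares two estimates for wild ramification over $p$-adically valued
function fields. Section \ref{s:different} approximates the different of a
$p$-extension by the volume of a lattice of logarithmic forms. The main step is
Theorem \ref{t:different}, which bounds this different in terms of centralizers
when $G$ has a generic extension. It rests on a residue calculation on the
Berkovich line. In Section \ref{s:groups} we produce extensions with large
different from the orders of Larson \cite{Lar76}. The view of the different as a
function on a Berkovich curve is taken from Cohen, Temkin, and Trushin
\cite{CTT16}, and we measure forms by the K\"ahler norm of \cite{Tem16}.

Theorem \ref{t:main} is only a necessary condition, and it is useful only when $p$
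is large compared with $c$. In particular, it does not decide Noether's problem for
the extraspecial groups of order $p^5$, and we leave that case open.

\subsection*{Notations}
Throughout, $p$ is an odd prime and $\varepsilon=1/(p-1)$. We identify $\mathbb{C}$,
as an abstract field, with the completion $\Cp$ of an algebraic closure of
$\mathbb{Q}_p$. Valuations are additive, with $v(p)=1$. For $a\in\mathbb{Q}$ we fix
an element $p^a\in\Cp$ of valuation $a$. The valuation ring and the completion of a
valued field $F$ are $\OO_F$ and $\widehat F$. By a $G$-torsor over a field we mean
a Galois $G$-algebra, not necessarily a field. We fix $G$ and a proper normal
subgroup $N$ of index $p^n$, and write
$$P=G/N,\qquad \kappa=\max_{g\in G\setminus N}\log_p|C_G(g)N/N|.$$

\section{The different of a valued function field}
\label{s:different}

\noindent
A {\it divisorial field} is a finitely generated extension $F$ of $\Cp$ with a real
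valuation $v$ extending that of $\Cp$, such that the residue field extension has
the same transcendence degree $m$ as $F/\Cp$. Its value group is $\mathbb{Q}$.
Finite extensions of $F$, with any extension of $v$, are divisorial, and so are
subfields of finite index containing $\Cp$. By the stability theorem \cite{Kuh10},
the local degree $[\widehat L:\widehat F]$ of a finite extension $L/F$ equals its
residue degree.

Let $x_1,\ldots,x_m\in\OO_F$ lift a separating transcendence basis of the residue
field. Then $\OO_F$ is a localization of an \'etale algebra over the Gauss
valuation ring of $\Cp(x_1,\ldots,x_m)$. Hence
$$\Omega_F:=\Omega^1_{\OO_F/\OO_{\Cp}}\subset\Omega^1_{F/\Cp}$$
is a free $\OO_F$-module with basis $\dlog x_1,\ldots,\dlog x_m$. It contains
$\dlog f$ for every $f\in F^\times$, since $f$ is a constant times a unit. The
valuation of a form of top degree is the valuation of its coordinate with respect
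to a generator of $\bigwedge^m\Omega_F$.

For lattices $A\subseteq B$ over a valuation ring, let $[B:A]$ be the valuation of
the determinant of the inclusion. The {\it different} of a finite extension $L/F$
of divisorial fields is the number
$$\delta(L/F)=[\Omega_L:\OO_L\Omega_F].$$
It is additive in towers. It vanishes when the residue extension is separable,
since then the same $x_j$ serve for both fields.

\begin{lemma}
\label{l:kummer}
Let $L=F(z)$ be an extension of divisorial fields with $z^p\in F^\times$.
\begin{enumerate}
\item[(a)] $\delta(L/F)\le\log_p[\widehat L:\widehat F]$.
\item[(b)] The module $\Omega_L/\OO_L\Omega_F$ is cyclic, and
$p^\varepsilon\Omega_L\subseteq\OO_L\Omega_F+\OO_L\dlog z$.
\item[(c)] If an automorphism $\sigma\ne1$ of $L/F$ preserves $v$, and
$v(\sigma y-y)\ge s$ for all $y\in\OO_L$, then $\delta(L/F)\ge(p-1)s$.
\end{enumerate}
\end{lemma}

\begin{proof}
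If the local degree is $1$, then $\delta(L/F)=0$ and (c) is vacuous. So let the
residue degree be $p$, and scale $z$ so that $v(z)=0$. Then $\OO_L$ has an
$\OO_F$-basis containing $1$. Expanding $z$ in it, we get $z=b+\pi w$, where
$b\in\OO_F$, $\pi\in\OO_{\Cp}$, and the residue of $w\in\OO_L$ is not in the residue
field of $F$. Thus $\OO_L=\OO_F[w]$, and $\Omega_L/\OO_L\Omega_F$ is generated by
$dw$. If $f$ is the minimal polynomial of $w$ and $\sigma z=\zeta z$, then
$\sigma w-w=(\zeta-1)z/\pi$, so
$$\delta(L/F)=v(f'(w))=(p-1)\,v(\sigma w-w)=1-(p-1)\,v(\pi).$$
This proves (a) and (c), and shows that $v(\pi)\le\varepsilon$. Now (b) follows
from $\pi\,dw=z\dlog z-db$.
\end{proof}

\begin{lemma}
\label{l:trace}
Let $L/F$ be a finite extension of divisorial fields, and suppose that the
valuation of $F$ has only one extension to $L$. Then
$v(\Tr_{L/F}b)\ge v(b)+\delta(L/F)$ for all $b\in L$.
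\end{lemma}

\begin{proof}
For any finite extension define $\delta'$ by
$\Tr(\OO_{\widehat L})=p^{\delta'}\OO_{\widehat F}$. It suffices to prove that
$\delta'=\delta$. Both are additive in towers, so we may assume that the extension
is Galois. Its inertia group is a $p$-group, as the value group is divisible. We
are thus reduced to unramified extensions, where both numbers vanish, and to cyclic
extensions of residue degree $p$. For the latter, both equal $v(f'(w))$, by the
previous proof and Euler's formula for the inverse different.
\end{proof}

Choose a central series $P=P_0>P_1>\cdots>P_n=1$ with factors of order $p$, and
characters $\chi_i:P_{i-1}\to\mu_p$ with kernel $P_i$. If $P$ is elementary
abelian, extend each $\chi_i$ to $P$ and put $\tau_i=3\varepsilon$. Otherwise put
$\tau_i=(4i-1)\varepsilon$. In both cases
$\sum_i(\tau_i+\varepsilon)=e(P)\varepsilon$.

Let $T$ be a $G$-torsor over a field $F\supseteq\Cp$, and put $L=T^N$ and
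$L_i=L^{P_i}$. A {\it Kummer system} is a sequence $z=(z_1,\ldots,z_n)$ of units of
$L$ such that $\gamma z_i=\chi_i(\gamma)z_i$ for all $\gamma$ in the domain of
$\chi_i$. Such systems exist by Hilbert's Theorem 90, and they also exist for
Galois algebras over local rings. We have $L_i=L_{i-1}[z_i]$ and
$z_i^p\in L_{i-1}$. If $z'$ is another system, then $z_i'/z_i$ lies in $L_{i-1}$,
and it lies in $F$ when $P$ is elementary abelian. Since the series is central,
$\gamma z$ is a Kummer system for every $\gamma\in P$.

Now let $F$ be divisorial. Extend $v$ to an algebraic closure $\overline F$ with
valuation ring $\Ob$, and choose an $F$-homomorphism $\iota:L\to\overline F$. Put
$$\theta_i=p^{\tau_i}\dlog\iota(z_i),\qquad
\Lambda=\Ob\Omega_F+\sum_{i=1}^n\Ob\theta_i,$$
and define
$$\lambda(T)=[\Lambda:\Ob\Omega_F],\qquad\delta(T)=\delta(\iota(L)/F).$$
The weights $\tau_i$ are chosen so that the generators $\theta_i$ are almost
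canonical.

\begin{lemma}
\label{l:lattice}
Let $T$ be a $G$-torsor over a divisorial field $F$.
\begin{enumerate}
\item[(a)] The lattice $\Lambda$ does not depend on $z$ or $\iota$. A different
choice changes each $\theta_i$ by an element of $p^{3\varepsilon}\Lambda$.
\item[(b)] $\delta(T)-e(P)\varepsilon\le\lambda(T)\le\delta(T)
\le\log_p[\widehat{\iota(L)}:\widehat F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Omega_i=\Ob\Omega_{\iota(L_i)}$ and
$\Lambda_i=\Omega_0+\sum_{j\le i}\Ob\theta_j$. Then $\Lambda_i\subseteq\Omega_i$.

(a) Replacing $\iota$ by $\iota\gamma$ is the same as replacing $z$ by $\gamma z$,
so we need only change $z$. If $P$ is elementary abelian, this changes $\theta_i$
by an element of $p^{3\varepsilon}\Omega_0$. In the other case we claim that
$p^{4i\varepsilon}\Omega_i\subseteq\Lambda_i$. This is clear for $i=0$. If it holds
for $i-1$, then
$$p^{\tau_i}\Omega_{i-1}\subseteq p^{3\varepsilon}\Lambda_{i-1},$$
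and Lemma \ref{l:kummer} (b) gives
$p^{4i\varepsilon}\Omega_i\subseteq p^{\tau_i}\Omega_{i-1}+\Ob\theta_i
\subseteq\Lambda_i$. This proves the claim. A change of $z$ alters $\theta_i$ by an
element of $p^{\tau_i}\Omega_{i-1}$, and (a) follows from the displayed inclusion.

(b) The last two inequalities follow from $\Lambda\subseteq\Omega_n$ and Lemma
\ref{l:kummer} (a). Since $\Lambda_{i-1}\subseteq\Omega_{i-1}$, Lemma
\ref{l:kummer} (b) gives
$$[\Lambda_i:\Lambda_{i-1}]\ge[\Omega_{i-1}+\Ob\theta_i:\Omega_{i-1}]
\ge[\Omega_i:\Omega_{i-1}]-\varepsilon-\tau_i.$$
Summing over $i$ yields the first inequality.
\end{proof}

All extensions of $v$ to $\overline F$ are conjugate, so $\lambda(T)$ depends only
on $T$ and the valued field $F$. We denote by $M$ the supremum of $\lambda(T)$ over
all $G$-torsors over all divisorial fields. By the lemma, $0\le M\le n$.

\section{Covers of the projective line}
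\label{s:line}

\noindent
Let $F$ be a divisorial field, with $x_1,\ldots,x_m$ as above. Put
$\omega=\dlog x_1\wedge\cdots\wedge\dlog x_m$ and $K=F(t)$. Let $\PP$ be the
Berkovich projective line over $\widehat F$. We use the following standard facts,
see \cite[Chapter 4]{Ber90} and \cite[Section 2]{Ber93}. The space $\PP$ is compact
and uniquely path connected, and its local rings are henselian. It has a basis of
connected open sets whose boundaries are finite sets of points of type $2$. A point
$\xi$ has a complete residue field $\mathcal{H}(\xi)$ with valuation $v_\xi$, and
$\xi\mapsto v_\xi(a)\in\mathbb{R}\cup\{\infty\}$ is continuous wherever $a\in K$ is
regular. If $\xi$ has type $2$, then $(K,v_\xi)$ is a divisorial field with
completion $\mathcal{H}(\xi)$.

For $W\subseteq\PP$ and $a\in K$, let $\Res_W(a\,dt)\in\widehat F$ be the sum of the
traces of the residues of $a\,dt$ at the closed points of
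$\mathbb{P}^1_{\widehat F}$ lying in $W$.

\begin{lemma}
\label{l:residue}
Let $\xi\in\PP$ have type $2$, and let $W$ be a connected component of
$\PP\setminus\{\xi\}$. Then $v(\Res_W(a\,dt))\ge v_\xi(a\,dt\wedge\omega)$ for all
$a\in K$.
\end{lemma}

\begin{proof}
By Krasner's lemma there are monic $f_1,f_2\in F[t]$, irreducible over $\widehat F$,
such that the zero of $f_1$ lies in $W$ and the zero of $f_2$ lies in another
component. Let $s$ be a constant multiple of $f_1^{\deg f_2}/f_2^{\deg f_1}$ with
$v_\xi(s)=0$. The function $v(f_i)/\deg f_i$ decreases strictly along the path from
the zero of $f_i$ to $\infty$, and is locally constant off this path. The two
functions agree where the two paths overlap. Hence $v(s)$ is strictly monotone on
the segment joining the two zeros, and locally constant off it. This segment passes
through $\xi$, so $W$ is the preimage of the open unit disc under $s:\PP\to\PP$. As
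this map is open, $\xi$ is the only preimage of the Gauss point. Thus $v_\xi$ is
the only extension to $K$ of the Gauss valuation $v_0$ of $F(s)$.

Write $a\,dt=b\,ds$ and $h=\Tr_{K/F(s)}b$. Residues commute with traces, so
$\Res_W(a\,dt)$ is the sum of the residues of $h\,ds$ in the open unit disc. This is
a coefficient of the Laurent expansion of $h$ on a thin annulus $r<|s|<1$, so its
valuation is at least $v_0(h)$. Finally, $ds\wedge\omega$ generates the top
exterior power of $\Omega_{F(s)}$, and Lemma \ref{l:trace} gives
$$v_0(h)\ge v_\xi(b)+\delta(K/F(s))=v_\xi(b\,ds\wedge\omega).\qedhere$$
\end{proof}

We also need the theorem of Ax \cite{Ax70}. Let $E$ be a complete valued field of
characteristic $0$ and residue characteristic $p$, and let $y$ be algebraic over
$E$. If $v(y-y')\ge d$ for all conjugates $y'$ of $y$, then there is $a\in E$ with
$v(a-y)\ge d-p/(p-1)^2$.

\begin{lemma}
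\label{l:ax}
Let $f\in K[Y]$ be monic, with coefficients regular at $\xi_0\in\PP$. For $\xi$ near
$\xi_0$, let $R_\xi$ be the set of roots of $f$ in an algebraic closure of
$\mathcal{H}(\xi)$, and let $d(\xi)$ be the minimum of $3\varepsilon$ and all
$v_\xi(y-y')$ with $y,y'\in R_\xi$. Then there are a neighbourhood $U$ of $\xi_0$ and
$a\in K$, regular on $U$, such that
$$v_\xi(a-y)\ge d(\xi)-2\varepsilon\qquad\text{for all }\xi\in U,\ y\in R_\xi.$$
\end{lemma}

\begin{proof}
We have $p/(p-1)^2<2\varepsilon$, and the elements of $K$ regular at $\xi_0$ have
dense image in $\mathcal{H}(\xi_0)$. Hence Ax's theorem gives an $a$ for which the
inequality is strict at $\xi_0$. The least valuation of a root of
$Y^r+\sum_jc_jY^{r-j}$ is $\min_jv(c_j)/j$. Applying this to the polynomials with
roots $a-y$ and $y-y'$, we see that $\min_yv_\xi(a-y)$ and $d(\xi)$ are continuous
in $\xi$. So the inequality holds near $\xi_0$.
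\end{proof}

\begin{proposition}
\label{p:line}
Let $\mathcal{T}$ be a $G$-torsor over $K$ that is unramified at $t=0$ and
$t=\infty$. Suppose that its fibre at $\infty$ is trivial, and let $T$ be its fibre
at $0$. Then
$$\lambda(T)\le\max\{M-\varepsilon,\ \kappa\}.$$
\end{proposition}

\begin{proof}
Put $\beta=\max\{M-\varepsilon,\kappa\}$ and $L=\mathcal{T}^N$. The idea is to apply
the residue theorem to a form on the cover $L$ which is almost invariant under $P$.

\smallskip
{\it Step 1. An almost invariant function.}
Extend the derivations $\partial_j=x_j\partial/\partial x_j$ of $F$ to $K$ by
$\partial_jt=0$, and then to $L$. Given sets $I\subseteq\{1,\ldots,n\}$ and
$J\subseteq\{1,\ldots,m\}$ of equal size and a Kummer system $z$ of $L$, put
$$y_z=\det\bigl(p^{\tau_i}\partial_jz_i/z_i\bigr)_{i\in I,\,j\in J}\in L.$$
Then $\gamma y_z=y_{\gamma z}$ for $\gamma\in P$. The $\partial_j$ preserve the local
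ring of every closed point of $\mathbb{P}^1_F$. If $L$ is unramified at such a point,
we can choose the $z_i$ to be units above it, and then $y_z$ is integral there. At
$0$ and $\infty$ the $\partial_j$ also preserve the maximal ideal, so $y_z$
specializes to the corresponding determinant for the fibre.

For a torsor over $F$ and for $\mathcal{T}$, respectively, we have
\begin{align*}
\iota(y_z)\,\omega&=\pm\bigwedge_{i\in I}\theta_i\wedge\bigwedge_{j\notin J}\dlog x_j,\\
\iota(y_z)\dlog t\wedge\omega&=\pm\dlog t\wedge\bigwedge_{i\in I}\theta_i
\wedge\bigwedge_{j\notin J}\dlog x_j.
\end{align*}
Over a divisorial field each right-hand side is a product of elements of the
relevant lattice $\Lambda$, so its valuation is at least $-\lambda$. By Lemma
\ref{l:lattice} (a), a change of $z$ or $\iota$ alters it by a form of valuation at
least $-\lambda+3\varepsilon$.

Every generating set of a lattice over a valuation ring contains a basis. We can
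therefore fix $I$ and $J$ so that $v(\iota y_z)=-\lambda(T)$ for the fibre $T$. By
the preceding paragraph, this holds for all choices of $z$ and $\iota$ for $T$.

For $\xi$ of type $2$, write $\lambda(\xi)$ for $\lambda(\mathcal{T})$ computed over
$(K,v_\xi)$, and put $\mu(\xi)=v_\xi(\dlog t\wedge\omega)\ge0$. As
$\lambda(\xi)\le M$, we have
\begin{align}
v_\xi(\iota y_z)+\mu(\xi)&\ge-\lambda(\xi),\label{eq:size}\\
v_\xi(\iota y_z-\iota y_{z'})+\mu(\xi)&\ge-M+3\varepsilon.\label{eq:osc}
\end{align}
Say that $a\in K$ is {\it good} at $\xi$ if $v_\xi(a-\iota y_z)+\mu(\xi)\ge-\beta$.
By \eqref{eq:osc}, this does not depend on $z$ or $\iota$. If $a$ and $a'$ are both
good at $\xi$, then
\begin{equation}
\label{eq:good}
v_\xi\bigl((a-a')\dlog t\wedge\omega\bigr)\ge-\beta.
\end{equation}

{\it Step 2. Local descent.}
We claim that every $\xi_0\in\PP$ has a neighbourhood $U$ and a function $a\in K$
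that is regular on $U$ and good at all points of type $2$ in $U$.

First let $\xi_0$ lie over a closed point $b$ of $\mathbb{P}^1_F$ at which $L$
ramifies. Let $D\le G$ be a decomposition group of $\mathcal{T}$ at $b$, with inertia
group $\langle g\rangle$. Then $g\notin N$. Since $F$ has characteristic zero and
contains all roots of unity, $D\le C_G(g)$. The torsor $\mathcal{T}$ reduces to $D$
over the fraction field of the henselian local ring at $b$. The local ring of $\PP$
at $\xi_0$ is henselian, so $\mathcal{T}$ also reduces to $D$ over $\mathcal{H}(\xi)$
for all $\xi\ne\xi_0$ near $\xi_0$. For such $\xi$ of type $2$, Lemma
\ref{l:lattice} (b) gives $\lambda(\xi)\le\log_p|DN/N|\le\kappa$. By
\eqref{eq:size}, we may take $a=0$.

At any other $\xi_0$, choose $z$ as in Step 1 so that the coefficients of
$f(Y)=\prod_{\gamma\in P}(Y-\gamma y_z)\in K[Y]$ are regular at $\xi_0$. Take $U$ and
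$a$ from Lemma \ref{l:ax}. For $\xi\in U$ of type $2$, inequality \eqref{eq:osc} and
$\mu(\xi),M\ge0$ give $d(\xi)+\mu(\xi)\ge-M+3\varepsilon$. Hence
$$v_\xi(a-\iota y_z)+\mu(\xi)\ge-M+\varepsilon\ge-\beta,$$
and the claim is proved.

Let $a_0$ and $a_\infty$ be the functions so obtained at $0$ and $\infty$. By Step 1,
the roots of $f$ at $0$ have valuation $-\lambda(T)$, and
$d(0)\ge-\lambda(T)+3\varepsilon$. The trivial torsor has $\lambda=0$, so the roots
at $\infty$ are integral and $d(\infty)=3\varepsilon$. It follows that
\begin{equation}
\label{eq:ends}
v(a_0(0))=-\lambda(T),\qquad v(a_\infty(\infty))\ge0.
\end{equation}

{\it Step 3. Summing the residues.}
Shrink each $U$ to a connected open neighbourhood of $\xi_0$ whose closure lies in
the original one and whose boundary is a finite set of points of type $2$. Take a
finite subcover that includes the neighbourhoods of $0$ and $\infty$. Let $S$
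consist of the boundary points of its members and the Gauss point. Every connected
component $W$ of $\PP\setminus S$ lies in a member of the subcover. So we can attach
to $W$ one of our finitely many functions, say $a_W$, that is regular on $W$ and
good at the points of $\partial W\subseteq S$. The points $0$ and $\infty$ lie in
different components, and for these we take $a_0$ and $a_\infty$. For each
$\xi\in S$ choose a function $a_\xi$ that is good at $\xi$.

For $\xi\in\partial W$, let $W_\xi$ be the component of $\PP\setminus\{\xi\}$
containing $W$. The sets $\PP\setminus W_\xi$, $\xi\in\partial W$, form a partition
of $\PP\setminus W$. Hence the residue theorem gives
$\Res_W=\sum_{\xi\in\partial W}\Res_{W_\xi}$. For fixed $\xi\in S$, the sets $W_\xi$
run once through the components of $\PP\setminus\{\xi\}$, so the sum of
$\Res_{W_\xi}(a_\xi\dlog t)$ over all $W$ with $\xi\in\partial W$ is zero. Therefore
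$$a_0(0)-a_\infty(\infty)=\sum_W\Res_W(a_W\dlog t)
=\sum_W\sum_{\xi\in\partial W}\Res_{W_\xi}\bigl((a_W-a_\xi)\dlog t\bigr).$$
Only finitely many terms are nonzero, since only finitely many poles occur. By Lemma
\ref{l:residue} and \eqref{eq:good}, each term on the right has valuation at least
$-\beta$. As $\beta\ge0$, it follows from \eqref{eq:ends} that $\lambda(T)\le\beta$.
\end{proof}

\begin{theorem}
\label{t:different}
Suppose that $\mathbb{C}(V)^G$ is retract rational. Then every $G$-torsor $T$ over a
divisorial field satisfies
$$\delta(T)\le\kappa+\frac{e(G/N)}{p-1}.$$
\end{theorem}

\begin{proof}
By Saltman's theorem \cite{Sal82,Sal84a}, there is a Galois $G$-cover of an open
subset $X$ of an affine space over $\Cp$ such that every $G$-torsor over every field
$F\supseteq\Cp$ is its fibre at an $F$-point of $X$. Let $T$ be a $G$-torsor over a
divisorial field $F$. Choose $F$-points $u$ and $u'$ of $X$ giving $T$ and the
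trivial torsor, and pull the cover back along $t\mapsto(u+tu')/(1+t)$. Proposition
\ref{p:line} gives $\lambda(T)\le\max\{M-\varepsilon,\kappa\}$. Taking the supremum
over $F$ and $T$, we get $M\le\max\{M-\varepsilon,\kappa\}$. Since $M$ is finite, this
forces $M\le\kappa$. Now apply Lemma \ref{l:lattice} (b).
\end{proof}

\section{Groups of exponent $p$}
\label{s:groups}

\noindent
It remains to construct torsors with large different. The next lemma is a special
case of Larson's construction of Hopf orders \cite{Lar76}. We include the short
proof.

\begin{lemma}
\label{l:larson}
Let $H$ be a finite group of exponent $p$ with a filtration of length $c$. Then $H$
acts faithfully on a free $\OO_{\Cp}$-module $A$ of finite rank in such a way that
$(h-1)A\subseteq p^{i\varepsilon/c}A$ for all $h\in H_i$.
\end{lemma}

\begin{proof}
For $h\in H_i\setminus H_{i+1}$ put $X_h=(h-1)/p^{i\varepsilon/c}$, and put $X_1=0$.
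Let $A$ be the unital $\OO_{\Cp}$-subalgebra of $\Cp[H]$ generated by these elements.
It contains $H$, which acts on it by left multiplication as required. We need only
show that $A$ is a finitely generated module, since it is then free.

With $[g,h]=g^{-1}h^{-1}gh$, the filtration property gives
$$X_hg=gX_{g^{-1}hg},\qquad X_gX_h-X_hX_g\in\OO_{\Cp}\,hg\,X_{[g,h]}.$$
Since $i\varepsilon/c\le\varepsilon$, expanding $(1+p^{i\varepsilon/c}X_h)^p=1$ shows
that $X_h^p$ is an $\OO_{\Cp}$-linear combination of lower powers of $X_h$. Fix an
ordering of $H$. By induction on the number of factors, $A$ is spanned over
$\OO_{\Cp}[H]$ by the ordered monomials in the $X_h$ with exponents less than $p$.
\end{proof}

\begin{proposition}
\label{p:wild}
Let $H$ be a subgroup of $G$ of exponent $p$ with a filtration of length $c$. Then
there is a $G$-torsor $T$ over a divisorial field with
$$\delta(T)\ge\frac1c\sum_{i=1}^c\log_p|H_iN/N|.$$
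\end{proposition}

\begin{proof}
Let $A$ be as in Lemma \ref{l:larson}, let $R$ be its symmetric algebra, and let $E$
be the fraction field of $R$ with the Gauss valuation. Then $E$ is divisorial, and
$H$ acts on it faithfully and preserves $v$. Every $y\in\OO_E$ is a quotient of
elements of $R$ with denominator of valuation zero. Hence
$v(hy-y)\ge i\varepsilon/c$ for $h\in H_i$.

Put $F=E^H$, and let $T$ be the $G$-torsor over $F$ induced from $E/F$. Then
$\delta(T)=\delta(E^{H\cap N}/F)$. Refine the series $H_i(H\cap N)$ to a normal
series from $H$ to $H\cap N$ with factors of order $p$. There are
$\log_p|H_iN/H_{i+1}N|$ factors between $H_i(H\cap N)$ and $H_{i+1}(H\cap N)$, and
each is generated by the image of an element of $H_i$. By Lemma \ref{l:kummer} (c),
each of them contributes at least $i/c$ to the different. Thus
$$\delta(T)\ge\sum_{i=1}^c\frac ic\log_p|H_iN/H_{i+1}N|
=\frac1c\sum_{i=1}^c\log_p|H_iN/N|.\qedhere$$
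\end{proof}

Theorem \ref{t:main} follows by combining Proposition \ref{p:wild} with Theorem
\ref{t:different}. To obtain Corollary \ref{c:large}, take $H_i=\gamma_i(G)$ and
multiply the inequality by $c$. The error term is then less than $1$, and the other
terms are integers.

\begin{proof}[Proof of Corollary \ref{c:covers}]
Put $j=1$ in case (a), so that $Q$ has class $2j<p$ in both cases. By the Lazard
correspondence, the graded Lie algebra of $Q$ is a free Lie algebra over
$\mathbb{F}_p$ truncated above degree $2j$.

We first show that $C_Q(g)\le\langle g\rangle\gamma_{j+1}(Q)$ whenever
$g\notin\gamma_{j+1}(Q)$. Suppose that $h$ centralizes $g$ and lies outside this
subgroup. Multiply $h$ by a power of $g$ so that the degree of its leading term is
as large as possible. Then the leading terms of $g$ and $h$ are linearly independent
and have degree at most $j$. Independent elements of a free Lie algebra do not
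commute, and their bracket has degree at most $2j$. So $[g,h]\ne1$, a contradiction.

Let $N$ be the preimage of $\gamma_{j+1}(Q)$ in $G$. By the above, $\kappa=1$. Let
$H$ be a Sylow $p$-subgroup of $G$, with $H_i=\gamma_i(H)$. Then $H_i$ maps onto
$\gamma_i(Q)$. It remains to check that the right-hand side in Theorem \ref{t:main}
exceeds $1$.

In case (a), $G/N$ is elementary abelian of rank $n=2c+1$, and
$$\frac nc-\frac{4n}{p-1}\ge\frac n{2c}>1.$$
In case (b), let $w_i$ be the dimension of the component of degree $i$ of the free
Lie algebra on two generators. Witt's formula $\sum_{i\mid r}iw_i=2^r$ shows that
$$\sum_{i=1}^c\log_p|H_iN/N|=\sum_{i\le j}iw_i\ge2^j,\qquad
n=\sum_{i\le j}w_i\le2^j.$$
The main term is therefore at least $2^j/(2^j-1)>1+2^{-j}$, while the error term is
at most $2^{2j+2}/(p-1)\le2^{-j}$.
\end{proof}

We end with two examples of order $p^5$, in the notation of \cite{Jam80}. The group
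$\Phi_6(1^5)$ is relatively free of exponent $p$ and class $3$ on two generators.
Take $N=\gamma_3(G)$ and $H_i=\gamma_i(G)$. Then $\kappa=1$, while the main term in
Theorem \ref{t:main} is $(3+1)/3$. The group $\Phi_{10}(1^5)$ has generators
$\alpha,\alpha_1,\ldots,\alpha_4$ with $[\alpha_i,\alpha]=\alpha_{i+1}$ for $i\le3$
and $[\alpha_1,\alpha_2]=\alpha_4$. Giving $\alpha$ weight $1$ and $\alpha_i$ weight
$i+1$ defines a filtration of length $5$. For $N=\langle\alpha_3,\alpha_4\rangle$ we
again have $\kappa=1$, while the main term is $(3+2+1)/5$. In both cases
$e(G/N)=24$, so neither field of invariants is retract rational when $p>121$. Thus
the same count detects the second group, whose Bogomolov multiplier is nonzero, and
the first, whose Bogomolov multiplier vanishes by \cite{Mor12}.

\end{document}
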